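\documentclass[11pt]{article}

\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}

\title{The Lane--Emden conjecture for unequal orders\\ and anisotropic kernels: integer exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $0<s,t<n/2$, and let $p,q$ be positive integers with $pq>1$. We prove the sharp Liouville theorem for the Lane--Emden system of unequal orders
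\[
 (-\Delta)^s u=v^p,\qquad (-\Delta)^t v=u^q\qquad\text{in }\R^n,
\]
taken in potential form. The system has a positive solution if and only if it has a radial one, and this happens if and only if $(s,t)$ lies on or below a monotone critical curve. No condition at infinity is imposed. The reduction to radial solutions holds for cyclic systems with any number of equations. For $s\ne t$ there is in general no Pohozaev identity, so the virial method that settled the case $s=t$ is not available. We instead expand a solution as a mixture of Gaussian fields on a tree, and compare it with a radial profile by the FKG inequality. The same expansion proves the Lane--Emden conjecture with integer exponents for anisotropic stable operators, whose kernels need not be symmetric in any hyperplane.
\end{abstract}

\section{Introduction}

For $0<s<n/2$, the fundamental solution of $(-\Delta)^s$ is a superposition of heat kernels:
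\begin{equation}\label{eq:heat}
 K_s(x)=c_{n,s}|x|^{2s-n}=\frac1{\Gamma(s)}\int_0^\infty\tau^{s-1}G_\tau(x)\dd\tau,
 \qquad G_\tau(x)=(4\pi\tau)^{-n/2}e^{-|x|^2/4\tau}.
\end{equation}
We study the system
\begin{equation}\label{eq:two}
 u=K_s*v^p,\qquad v=K_t*u^q\qquad\text{in }\R^n.
\end{equation}
A \emph{positive solution} of an integral system will always consist of finite, continuous, positive functions that satisfy the equations at every point. Remark~\ref{rem:pde} explains the passage to the differential system.

For $s=t$, the Lane--Emden conjecture asserts that there is no positive solution if
\begin{equation}\label{eq:sub}
 \frac1{p+1}+\frac1{q+1}>\frac{n-2s}{n}.
\end{equation}
It arose because, for the Laplacian, \eqref{eq:sub} is exactly the range in which there is no \emph{radial} solution \cite{Mitidieri,SerrinZou}. The conjecture was proved for $s=1$ by OpenAI \cite{OpenAI} and for $0<s<1$ by Mei and Wei \cite{MeiWei}. Weighted fractional and polyharmonic versions followed \cite{LiLuZhang,Le2026}, as did the classification on the critical hyperbola for $s=1$ \cite{GuoHuPengYuan}.

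Mei and Wei name unequal orders as a further problem \cite[Section~7]{MeiWei}. This problem is of a different nature. For $s\ne t$ the two equations no longer come from one interaction energy, and no formula for the critical curve is known, even for radial solutions. The method of scaling spheres \cite{Le2021} gives nonexistence when
\begin{equation}\label{eq:rectangle}
 p\le\frac{n+2s}{n-2t},\qquad q\le\frac{n+2t}{n-2s},
\end{equation}
with one inequality strict. Reflection arguments of this kind, including the refinements in \cite{BuscaManasevich,QuaasXia}, miss part of the subcritical range already for $s=t$. The original form of the conjecture still makes sense: \emph{there should be no positive solution unless there is a radial one}.

We prove this for integer exponents, and more generally for the cyclic system
\begin{equation}\label{eq:cyclic}
 u_i=K_{s_i}*u_{i+1}^{p_i}\quad\text{in }\R^n,\qquad i=1,\dots,m,
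\end{equation}
where the indices of $u_i,s_i,p_i$ are read modulo $m$. We also show that a single explicit radial sequence decides existence. Put
\begin{equation}\label{eq:iterates}
 T_iV=K_{s_i}*V^{p_i},\qquad W_0(x)=e^{-|x|^2},\qquad W_k=T_1T_2\cdots T_mW_{k-1}.
\end{equation}
Each $W_k$ is radial and nonincreasing, possibly infinite. If $W_k(0)<\infty$, its \emph{width} is
\[
 \ell_k=\sup\{|x|:W_k(x)\ge W_k(0)/2\}.
\]

\begin{theorem}[Sharp Liouville theorem for unequal orders]\label{thm:main}
Let $n,m\ge1$ and $0<s_i<n/2$. Let $p_1,\dots,p_m$ be positive integers with $p_1\cdots p_m>1$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item System \eqref{eq:cyclic} has a positive solution.
\item System \eqref{eq:cyclic} has a positive solution that is radial and nonincreasing.
\item Every $W_k(0)$ is finite, and $\sup_k\ell_k<\infty$.
\end{enumerate}
If these conditions hold, then \textup{(ii)} also holds for all orders $0<s_i'\le s_i$ and all real exponents $p_i'\ge p_i$.
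\end{theorem}

Our second result keeps the variational structure and gives up rotation invariance. Let $\mathsf N_S$ be the centered Gaussian density with covariance matrix $S$. We consider kernels
\begin{equation}\label{eq:mixture}
 K(x)=\int\mathsf N_S(x)\dd\lambda(S),\qquad \lambda(rA)=r^s\lambda(A)\quad(r>0),
\end{equation}
where $\lambda\ne0$ is a Borel measure on the positive definite $n\times n$ matrices. Such a kernel is even and homogeneous of degree $2s-n$. By \eqref{eq:heat}, $K_s$ is an example.

\begin{theorem}[Anisotropic Lane--Emden theorem]\label{thm:aniso}
Let $0<s<n/2$, and let $K$ be a kernel of the form \eqref{eq:mixture} that is finite and continuous on $\R^n\setminus\{0\}$. If $p,q$ are positive integers with $pq>1$ that satisfy \eqref{eq:sub}, then the system
\begin{equation}\label{eq:aniso}
 u=K*v^p,\qquad v=K*u^q
\end{equation}
has no positive solution.
\end{theorem}

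For $n\ge2$ and $0<s<1$, this covers the Green kernel of every symmetric $2s$-stable operator with bounded spectral density; see Remark~\ref{rem:stable}. To our knowledge the result is new even for the single equation $u=K*u^p$. Moving planes and the interval comparison of \cite{OpenAI,MeiWei} both need hyperplane symmetries that $K$ does not have in general.

Together, the two theorems give the following picture for \eqref{eq:two}.

\begin{corollary}[The critical curve]\label{cor:curve}
Let $p,q$ be positive integers with $pq>1$. There is a nonincreasing function $t_*:(0,n/2)\to[0,n/2]$ such that, for $0<s,t<n/2$, system \eqref{eq:two} has a positive radial solution if $t\le t_*(s)$, and no positive solution if $t>t_*(s)$. Moreover, with
\[
 s_0=\frac n2\Bigl(1-\frac1{p+1}-\frac1{q+1}\Bigr),
\]
there is a solution if $\max\{s,t\}\le s_0$, and there is none if $\min\{s,t\}>s_0$.
\end{corollary}

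\begin{proof}
Let $t_*(s)$ be the supremum of those $t$ for which a positive solution exists, with $\sup\emptyset=0$. The set of such pairs $(s,t)$ is relatively closed by Lemma~\ref{lem:bounded} below, so the first assertion follows from Theorem~\ref{thm:main}. At $(s_0,s_0)$, the extremals of the Hardy--Littlewood--Sobolev inequality give a smooth positive solution \cite{Lieb,Hang}. At $(\sigma,\sigma)$ with $\sigma>s_0$ there is none, by Theorem~\ref{thm:aniso}. The last sentence of Theorem~\ref{thm:main} gives the rest.
\end{proof}

For example, the system $(-\Delta)^su=v^2$, $(-\Delta)^tv=u^3$ in $\R^3$ has a positive solution when $s,t\le5/8$, and none when $s,t>5/8$. Condition \eqref{eq:rectangle} requires $3s+t\ge3$.

The integrality of the exponents is a real limitation of our method. Nonexistence extends to nearby real exponents, but we do not settle the problem for all real $p,q$; see Remark~\ref{rem:real}.

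\paragraph{Idea of the proof.}
We substitute the equations into one another $k$ times around the cycle. Since the exponents are integers, this writes $u_1(0)$ as an integral over the positions of the vertices of a tree. By \eqref{eq:heat}, each edge carries a time $\tau$, and the edge weights are Gaussian once the times are fixed. We regard the result as a measure on the times.

If the leaves carry Gaussians, this measure is explicit and satisfies the FKG condition. If they carry a bounded solution, its density is multiplied by an increasing function of the times. If the vertices carry additional radially decreasing weights, it is multiplied by a decreasing function. The time on the top edge is therefore stochastically larger for the solution than for a radial profile with a Gaussian cutoff.

On the other hand, if there is no radial solution, a fixed point argument produces such a profile that is dilated by a factor $\rho>1$ in every cycle. Its top time grows like $\rho^{2k}$, whereas the top time of a solution has a law independent of $k$. This is the contradiction. The location of the critical curve never enters.

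\paragraph{Relation with earlier methods.}
The rescaling in Section~\ref{sec:prelim} is the doubling argument of Pol\'a\v cik, Quittner and Souplet \cite{PQS}. Solutions of equations like \eqref{eq:aniso} appear as boundary laws of Markov fields on trees in Zachary \cite{Zachary}. Gradient fields with Gaussian mixture weights were studied by Biskup and Koteck\'y \cite{BiskupKotecky}, and Buchholz \cite{Buchholz} used the FKG property of the resulting determinantal measure. Expanding an integer power of a Gaussian mixture is also the starting point of the heat-flow monotonicity of Bennett, Carbery and Tao \cite{BCT}. We do not know of an earlier use of these tree measures for Liouville theorems. The proof of Theorem~\ref{thm:aniso} follows the outline of \cite{OpenAI,MeiWei}, where a universal energy bound is played against scaling. We replace their interval inequality by a count of Gaussian degrees of freedom.

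\paragraph{Organization.}
Section~\ref{sec:prelim} reduces the problem to bounded solutions with semiconvex logarithm. Section~\ref{sec:radial} proves the radial alternative. Section~\ref{sec:tree} contains the comparison on trees and the proof of Theorem~\ref{thm:main}. Section~\ref{sec:aniso} proves Theorem~\ref{thm:aniso}.

\section{Scaling, compactness, and semiconvexity}\label{sec:prelim}

In this section and the next, the $p_i$ are arbitrary positive real numbers with $\Pi=p_1\cdots p_m>1$. The relations $\alpha_i+2s_i=p_i\alpha_{i+1}$ then have a unique cyclic solution, and all $\alpha_i$ are positive. System \eqref{eq:cyclic} is invariant under translations and under
\begin{equation}\label{eq:scaling}
 u_i(x)\longmapsto R^{\alpha_i}u_i(Rx),\qquad R>0.
\end{equation}
We call a kernel \emph{admissible} if it is positive and continuous on $\R^n\setminus\{0\}$ and homogeneous of a degree $2s-n\in(-n,0)$.

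\subsection{Limits of potentials}

\begin{lemma}\label{lem:limit}
Let $K$ be admissible, $g_k\ge0$, and $w_k=K*g_k$. Suppose that on each ball, $g_k$ and $w_k$ are uniformly bounded for large $k$. Then a subsequence of $w_k$ converges locally uniformly to some $w$. If $g_k\to g$ locally uniformly along this subsequence, then $w=c+K*g$ for a constant $c\ge0$. The same holds for $w_k=K_{\sigma_k}*g_k$ with $\sigma_k\to s\in(0,n/2)$ and $K=K_s$.
\end{lemma}

\begin{proof}
Write $w_k=K*(g_k\one_{B_R})+h_{k,R}$. The first terms are equicontinuous on $B_{R/2}$, because $K$ is locally integrable. By homogeneity and continuity there is a modulus of continuity $\omega$ such that
\[
 K(x-y)\le\bigl(1+\omega(|x-x'|/R)\bigr)K(x'-y)\qquad\text{for }x,x'\in B_{R/2},\ |y|\ge R.
\]
Hence $0\le h_{k,R}(x)\le(1+\omega(|x-x'|/R))h_{k,R}(x')$. This gives equicontinuity, and so the first assertion. The limit $w-K*(g\one_{B_R})$ satisfies the same inequalities. Letting $R\to\infty$ shows that $w-K*g$ is a nonnegative constant. For Riesz kernels, all these estimates are locally uniform in the order.
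\end{proof}

In our applications the constants vanish. Indeed, suppose that the functions
\begin{equation}\label{eq:constants}
 u_i=c_i+K_{s_i}*u_{i+1}^{p_i},\qquad c_i\ge0,
\end{equation}
are finite and nonnegative. An admissible kernel has infinite integral, so $c_{i+1}>0$ would make $u_i$ infinite. Thus all $c_i$ are zero. If the $u_i$ are continuous and one of them is not identically zero, then all are positive.

\begin{lemma}\label{lem:bounded}
If \eqref{eq:cyclic} has a positive solution, then it has a bounded one. The same is true with admissible kernels in place of the $K_{s_i}$. The set of parameters $(s_i,p_i)_i$ for which \eqref{eq:cyclic} has a positive solution is relatively closed in $\{0<s_i<n/2,\ p_i>0,\ \Pi>1\}$.
\end{lemma}

\begin{proof}
Let $M=\max_iu_i^{1/\alpha_i}$. For every $k$ there is a point $x_k$ such that $M\le2M(x_k)$ on the ball of radius $k/M(x_k)$ about $x_k$. Otherwise we could construct a convergent sequence of points along which $M$ doubles at each step, contradicting continuity. After translation and scaling we obtain solutions with $M(0)=1$ and $M\le2$ on $B_k$. By Lemma~\ref{lem:limit} and \eqref{eq:constants}, a subsequence converges to a positive solution with $M(0)=1$ and $M\le2$ everywhere. The same lemma, applied to solutions normalized in this way, proves closedness.
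\end{proof}

\subsection{Semiconvexity of the logarithm}

\begin{lemma}\label{lem:semiconvex}
If $(u_i)$ is a bounded positive solution of \eqref{eq:cyclic}, then each $u_i$ is smooth and $D^2\log u_i$ is bounded on $\R^n$.
\end{lemma}

\begin{proof}
By \eqref{eq:scaling} we may assume $u_i\le\delta$ for all $i$, with $\delta$ to be chosen. The constants below do not depend on $\delta$. Put
\[
 \tilde K_i=\min\{K_{s_i},c_{n,s_i}\},\qquad \tilde u_i=\tilde K_i*u_{i+1}^{p_i}\le u_i.
\]
Since $|\nabla\log\tilde K_i|\le n$, we have $\tilde u_i(y)\le e^{n|x-y|}\tilde u_i(x)$. The function $K_{s_i}-\tilde K_i$ is integrable and vanishes outside $B_1$, and $\tilde K_i$ is constant on $B_1$. Therefore
\begin{equation}\label{eq:near-far}
 u_i(x)\le\tilde u_i(x)+C\sup_{B_1(x)}u_{i+1}^{p_i},
 \qquad
 \tilde u_{i+1}(x)^{p_i}\le C\tilde u_i(x).
\end{equation}
Apply the first inequality once around the cycle, and use the second to absorb the terms containing $\tilde u_{i+1},\tilde u_{i+2},\dots$. This gives
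\[
 u_i(x)\le C\tilde u_i(x)+C\sup_{B_m(x)}u_i^\Pi
 \le C\tilde u_i(x)+C\delta^{\Pi-1}\sup_{B_m(x)}u_i.
\]
The finite function $u_i^*(x)=\sup_yu_i(y)e^{-n|x-y|}$ thus satisfies $u_i^*\le C\tilde u_i+Ce^{nm}\delta^{\Pi-1}u_i^*$. For small $\delta$ we get $u_i^*\le C\tilde u_i$. Together with \eqref{eq:near-far}, this yields
\begin{equation}\label{eq:harnack}
 u_i(y)\le Ce^{n|x-y|}u_i(x),\qquad u_{i+1}^{p_i}\le Cu_i.
\end{equation}

Now fix $x_0$ and put $w_i=u_i(x_0+\cdot)/u_i(x_0)$. By \eqref{eq:harnack},
\[
 w_i=\kappa_iK_{s_i}*w_{i+1}^{p_i},\qquad 0<\kappa_i\le C,\qquad C^{-1}\le w_i\le C\ \text{ on }B_2.
\]
Split the source with a smooth cutoff. On a smaller ball, each derivative of the far part is bounded by a multiple of $w_i$, because $|D^jK_{s_i}(z)|\le C_j|z|^{-j}K_{s_i}(z)$. The near part gains any H\"older order below $2s_i$ over its source \cite[Chapter~V]{Stein}. Repeating this finitely many times on shrinking balls gives $\|w_i\|_{C^j(B_1)}\le C_j$ for each $j$, uniformly in $x_0$.
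\end{proof}

\section{The radial alternative}\label{sec:radial}

Let $\mathcal C$ be the set of continuous, radial, nonincreasing functions $V:\R^n\to[0,1]$ with $V(0)=1$. For $\eps>0$ put
\[
 \chi_\eps(x)=e^{-\eps|x|^2},\qquad T_i^\eps V=K_{s_i}*(\chi_\eps V)^{p_i}.
\]
An \emph{expanding profile} for the parameters $(s_i,p_i)$ is a function $V\in\mathcal C$ such that
\begin{equation}\label{eq:profile}
 V(x)=c\,(T_1^\eps\cdots T_m^\eps V)(\rho x)\qquad\text{for some }c>0,\ \eps>0,\ \rho>1.
\end{equation}

\begin{proposition}[Radial alternative]\label{prop:alternative}
If there is no expanding profile, then \eqref{eq:cyclic} has a positive, radial, nonincreasing solution.
\end{proposition}

\begin{proof}
Fix $0<\eps<1$, and put $\rho=1+\eps$ and $\mathcal SV(x)=(T_1^\eps\cdots T_m^\eps V)(\rho x)$. Each $T_i^\eps$ is continuous for the uniform norm on nonnegative bounded continuous functions, and it preserves radial monotonicity. It maps a bounded set to a bounded equicontinuous family that decays uniformly at infinity. Hence
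\[
 V\longmapsto\frac{\mathcal SV+(1-\mathcal SV(0))_+}{\max\{1,\mathcal SV(0)\}}
\]
is a continuous map of the closed convex set $\mathcal C$ into a compact subset of $\mathcal C$. By Schauder's theorem it has a fixed point $V$. If $\mathcal SV(0)\ge1$, then $V$ is an expanding profile, which is excluded. Thus
\[
 V=\delta+\mathcal SV\qquad\text{with }0<\delta\le1.
\]

Put $U_{m+1}=V$ and $U_i=T_i^\eps U_{i+1}$ for $i=m,\dots,1$. Then $U_1\le1$ and $U_{m+1}\le1$. Let $e$ be a unit vector. Restricting the convolution to $B_1$ gives the first of the inequalities
\[
 U_i(e)\ge c\,U_{i+1}(e)^{p_i},\qquad U_i(0)\le C\,U_{i+1}(0)^{p_i}+C\,U_i(e).
\]
The second holds because $K_{s_i}(y)\le CK_{s_i}(y-e)$ for $|y|\ge1$. The constants do not depend on $\eps$. By increasing induction on $i$, the first inequality bounds every $U_i(e)$. By decreasing induction, the second then bounds every $U_i(0)=\sup U_i$.

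Let $\eps\to0$ and apply Lemma~\ref{lem:limit}. Along a subsequence, $\delta$ converges and $U_1,\dots,U_m$ converge locally uniformly. So does $V=\delta+U_1(\rho\,\cdot)$. Denote the limits of $V,U_2,\dots,U_m$ by $u_1,\dots,u_m$. They are radial and nonincreasing, they satisfy \eqref{eq:constants}, and $u_1(0)=1$. Hence they form a positive solution.
\end{proof}

\section{Gaussian comparison on a finite tree}\label{sec:tree}

From now on the $p_i$ are positive integers. We use two classical inequalities. Monotonicity on $(0,\infty)^d$ refers to the coordinatewise order.

\medskip\noindent
\emph{The FKG inequality} \cite{FKG,KarlinRinott}. Let $\mu$ be a probability measure on $(0,\infty)^d$ with a positive $C^2$ density $\varphi$ such that $\partial_a\partial_b\log\varphi\ge0$ for $a\ne b$. If $F_1,F_2\ge0$ are both nondecreasing, or both nonincreasing, then
\[
 \int F_1F_2\dd\mu\ge\int F_1\dd\mu\int F_2\dd\mu.
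\]
Unbounded functions are covered by truncation.

\medskip\noindent
\emph{Anderson's inequality} \cite{Anderson}. If $Y,Z$ are independent centered Gaussian vectors and $A=-A$ is convex, then $\Pp(Y+Z\in A)\le\Pp(Y\in A)$.

\subsection{The tree expansion}

Fix $k\ge1$. Let $\mathcal T$ be the tree with levels $1,\dots,km$ that has a single vertex $o$ at level $1$, and in which each vertex at level $j<km$ has $p_j$ children. Write $|w|$ for the level of $w$, $w^-$ for its parent, and $\mathcal L$ for the set of vertices at level $km$. Let $(\xi_w)_{w\in\mathcal T}$ be independent standard Gaussian vectors in $\R^n$. For $\tau\in(0,\infty)^{\mathcal T}$ define
\[
 X_w=X_{w^-}+\sqrt{2\tau_w}\,\xi_w,\qquad X_{o^-}=0.
\]

\begin{lemma}[Tree expansion]\label{lem:expansion}
Let $h_1,\dots,h_{km}$ be nonnegative Borel functions on $\R^n$. Put $Z_{km+1}=1$ and $Z_j=K_{s_j}*(h_jZ_{j+1}^{p_j})$ for $j=km,\dots,1$. Then the measure
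\begin{equation}\label{eq:tree-measure}
 \E\Bigl[\prod_{w\in\mathcal T}h_{|w|}(X_w)\Bigr]\prod_{w\in\mathcal T}\frac{\tau_w^{s_{|w|}-1}\dd\tau_w}{\Gamma(s_{|w|})}
\end{equation}
has total mass $Z_1(0)$. Its marginal in $\tau_o$ has density
\begin{equation}\label{eq:marginal}
 \Gamma(s_1)^{-1}\tau_o^{s_1-1}\bigl(G_{\tau_o}*(h_1Z_2^{p_1})\bigr)(0).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:heat},
\[
 Z_j(x)=\frac1{\Gamma(s_j)}\int_0^\infty\tau^{s_j-1}\,\E\bigl[(h_jZ_{j+1}^{p_j})(x+\sqrt{2\tau}\,\xi)\bigr]\dd\tau.
\]
Write $Z_{j+1}^{p_j}$ as a product of $p_j$ copies of the same formula at level $j+1$, with independent variables. Continue down to the leaves and apply Tonelli's theorem.
\end{proof}

\subsection{The reference measure}

Let $\mu_k$ be the measure \eqref{eq:tree-measure} with $h_j=1$ for $j<km$ and $h_{km}=W_0^{p_m}$. In this case $Z_1=W_k$, so $\mu_k$ has mass $W_k(0)$. The expectation in \eqref{eq:tree-measure} is
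\[
 \Phi(\tau)=\E\exp\Bigl(-p_m\sum_{l\in\mathcal L}|X_l|^2\Bigr).
\]
If $W_k(0)<\infty$, we let $\sigma_k$ be a random variable with the law of $\tau_o$ under $\mu_k/W_k(0)$.

For a function $H\ge0$ on $(\R^n)^{\mathcal T}$, put
\[
 J_H(\tau)=\Phi(\tau)^{-1}\,\E\Bigl[H(X)\exp\Bigl(-p_m\sum_{l\in\mathcal L}|X_l|^2\Bigr)\Bigr].
\]

\begin{lemma}\label{lem:reference}
The following statements hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $W_k(0)<\infty$, then $\mu_k/W_k(0)$ satisfies the FKG inequality.
\item If $H$ is convex, then $J_H$ is nondecreasing and $J_H\ge H(0)$.
\item If $H(x)=\prod_wH_w(x_w)$, where each $H_w\ge0$ is radial and nonincreasing, then $J_H$ is nonincreasing.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\one_w\in\R^{\mathcal L}$ be the indicator vector of the leaves in the subtree rooted at $w$. The $n$ coordinates of $(X_l)_{l\in\mathcal L}$ are independent, each with covariance $2\sum_w\tau_w\one_w\one_w^{\mathsf T}$. Therefore
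\[
 \Phi(\tau)=(\det A)^{-n/2},\qquad A=I+4p_m\sum_w\tau_w\one_w\one_w^{\mathsf T},
\]
and
\[
 \partial_{\tau_w}\partial_{\tau_{w'}}\log\Phi=8np_m^2\bigl(\one_w^{\mathsf T}A^{-1}\one_{w'}\bigr)^2\ge0.
\]
Each of the other factors in the density of $\mu_k$ depends on one variable only. This proves (a).

Next, $J_H(\tau)=\E H(Y^\tau)$, where $Y^\tau$ is the centered Gaussian vector in $(\R^n)^{\mathcal T}$ with density proportional to
\[
 \exp\Bigl(-\sum_{w\in\mathcal T}\frac{|x_w-x_{w^-}|^2}{4\tau_w}-p_m\sum_{l\in\mathcal L}|x_l|^2\Bigr),\qquad x_{o^-}=0.
\]
As $\tau$ increases, the inverse covariance of $Y^\tau$ decreases, and so its covariance increases. For $\tau\le\tau'$, the vector $Y^{\tau'}$ thus has the law of $Y^\tau+Z$, with $Z$ an independent centered Gaussian vector. Jensen's inequality gives (b). In (c), the layer-cake formula writes $H$ as a superposition of indicators of products of centered balls. These sets are symmetric and convex, so Anderson's inequality applies.
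\end{proof}

\subsection{The two comparisons}

\begin{proposition}[A solution bounds the top time]\label{prop:upper}
If \eqref{eq:cyclic} has a positive solution, then $W_k(0)<\infty$ for all $k$, and
\[
 \lim_{r\to\infty}\ \sup_k\Pp(\sigma_k>r)=0.
\]
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:bounded} and~\ref{lem:semiconvex} and the scaling \eqref{eq:scaling}, there is a bounded positive solution for which $\log u_1(x)+|x|^2$ is convex. We fix it, independently of $k$. The function
\[
 H(x)=\prod_{l\in\mathcal L}\bigl(u_1(x_l)e^{|x_l|^2}\bigr)^{p_m}
\]
is log-convex, hence convex.

Apply Lemma~\ref{lem:expansion} with $h_j=1$ for $j<km$ and $h_{km}=u_1^{p_m}$. Then $Z_j=u_j$ for $j\le km$, and the measure \eqref{eq:tree-measure} is $J_H\mu_k$. Its mass is $u_1(0)$. Since $J_H\ge H(0)>0$, the measure $\mu_k$ is finite.

Both $J_H$ and $\one_{\{\tau_o>r\}}$ are nondecreasing. The FKG inequality and \eqref{eq:marginal} give
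\[
 \Pp(\sigma_k>r)\le\frac{\int_{\{\tau_o>r\}}J_H\dd\mu_k}{\int J_H\dd\mu_k}
 =\frac1{\Gamma(s_1)u_1(0)}\int_r^\infty\tau^{s_1-1}(G_\tau*u_2^{p_1})(0)\dd\tau.
\]
The right-hand side is independent of $k$, and it is the tail of a convergent integral.
\end{proof}

\begin{proposition}[An expanding profile drives the top time to infinity]\label{prop:lower}
Assume $W_k(0)<\infty$ for all $k$. Suppose that there is an expanding profile for real parameters $(s_i',p_i')$ with $0<s_i'\le s_i$ and $p_i'\ge p_i$. Then $\sigma_k\to\infty$ in probability.
\end{proposition}

\begin{proof}
Let $V,c,\eps,\rho$ be as in \eqref{eq:profile}, for the primed parameters. Put $U_{m+1}=V$ and
\[
 U_i=K_{s_i'}*(\chi_\eps U_{i+1})^{p_i'}\quad(i=m,\dots,1),\qquad\text{so that}\quad U_{m+1}=c\,U_1(\rho\,\cdot).
\]
These functions are positive, bounded, radial and nonincreasing. Set $r_b=\eps^{1/2}\rho^{k-b}$. For $j=(b-1)m+i$ with $b\ge1$ and $1\le i\le m$, define
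\[
 \hat U_j(x)=U_i(x/r_b),\qquad \hat\chi_j(x)=\chi_\eps(x/r_b).
\]
Since $U_{m+1}(x/r_b)=c\,U_1(x/r_{b+1})$, there are constants $c_j>0$ such that
\begin{equation}\label{eq:chain}
 \hat U_j=c_jK_{s_j'}*(\hat\chi_j\hat U_{j+1})^{p_j'}\qquad(j\ge1).
\end{equation}
The scales were chosen so that $\hat\chi_{km}=W_0$. Define
\[
 H_j=\hat\chi_j^{\,p_j'}\,\hat U_{j+1}^{\,p_j'-p_j}\quad(j<km),\qquad
 H_{km}=W_0^{\,p_m'-p_m}\,\hat U_{km+1}^{\,p_m'},\qquad
 H(x)=\prod_wH_{|w|}(x_w).
\]
Every $H_j$ is radial and nonincreasing, because $p_j'\ge p_j$.

Apply Lemma~\ref{lem:expansion} on the same tree $\mathcal T$, with the orders $s_j'$ in place of $s_j$. Take $h_j=H_j$ for $j<km$ and $h_{km}=H_{km}W_0^{p_m}$. By \eqref{eq:chain} and decreasing induction, $Z_j$ is a constant multiple of $\hat U_j$ for $j\le km$. The measure \eqref{eq:tree-measure} is therefore finite. Up to a constant factor it equals $J\mu_k$, where
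\[
 J(\tau)=J_H(\tau)\prod_w\tau_w^{s_{|w|}'-s_{|w|}}.
\]
This function is nonincreasing, by Lemma~\ref{lem:reference}(c) and $s_j'\le s_j$.

Let $\sigma$ be a positive random variable with density proportional to
\[
 \tau^{s_1'-1}\bigl(G_\tau*(\chi_\eps U_2)^{p_1'}\bigr)(0).
\]
Its law does not depend on $k$. By \eqref{eq:marginal} and scaling, the law of $\tau_o$ under the normalization of $J\mu_k$ is that of $r_1^2\sigma$. The FKG inequality for $J$ and $\one_{\{\tau_o\le r\}}$ now gives, for every $r>0$,
\[
 \Pp(\sigma_k\le r)\le\Pp\bigl(\eps\rho^{2(k-1)}\sigma\le r\bigr)\longrightarrow0\qquad(k\to\infty).\qedhere
\]
\end{proof}

\subsection{Widths and proof of the main theorem}

It remains to translate between $\sigma_k$ and $\ell_k$.

\begin{lemma}\label{lem:width}
If $W_k(0)<\infty$, then for all $x\in\R^n$ and $r>0$,
\[
 \frac{W_k(x)}{W_k(0)}\ge\E\,e^{-|x|^2/4\sigma_k},
 \qquad
 \int_{B_{\ell_k}}G_{2r}\le C\,\Pp(\sigma_k>r),
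\]
where $C$ depends only on $s_1$.
\end{lemma}

\begin{proof}
Write $W_k=K_{s_1}*F$ with $F$ radial and nonincreasing, and put $\phi(\tau)=(G_\tau*F)(0)$. By \eqref{eq:marginal}, the density of $\sigma_k$ is $\tau^{s_1-1}\phi(\tau)/(\Gamma(s_1)W_k(0))$. Since $F$ is even and $\cosh\ge1$, we have $(G_\tau*F)(x)\ge e^{-|x|^2/4\tau}\phi(\tau)$. Integration in $\tau$ gives the first inequality.

The function $\phi(\tau)=\E F(\sqrt{2\tau}\,\xi)$ is nonincreasing. Hence
\begin{align*}
 \Gamma(s_1)(G_{2r}*W_k)(0)&=\int_0^\infty\tau^{s_1-1}\phi(\tau+2r)\dd\tau\\
 &\le\frac{(2r)^{s_1}}{s_1}\phi(2r)+\int_{2r}^\infty\tau^{s_1-1}\phi(\tau)\dd\tau
 \le C\int_r^\infty\tau^{s_1-1}\phi(\tau)\dd\tau.
\end{align*}
The second inequality follows, because $W_k\ge W_k(0)/2$ on $B_{\ell_k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (ii) implies (i).

Assume (i). By Proposition~\ref{prop:upper} and Lemma~\ref{lem:width}, all $W_k(0)$ are finite, and there is $r>0$ such that $\int_{B_{\ell_k}}G_{2r}\le1/2$ for all $k\ge1$. Thus the $\ell_k$ are bounded, which is (iii).

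Assume (iii), and let $0<s_i'\le s_i$ and $p_i'\ge p_i$. Suppose that these parameters admit an expanding profile. Then Proposition~\ref{prop:lower} and Lemma~\ref{lem:width} give $W_k(x)/W_k(0)\to1$ for every $x$. Hence $\ell_k\to\infty$, contrary to (iii). So there is no expanding profile, and Proposition~\ref{prop:alternative} yields a positive, radial, nonincreasing solution for $(s_i',p_i')$. This proves (ii) and the final assertion.
\end{proof}

\section{Equipartition and anisotropic kernels}\label{sec:aniso}

Let $K,p,q$ be as in Theorem~\ref{thm:aniso}. By Lemma~\ref{lem:bounded}, it suffices to exclude bounded positive solutions $(u,v)$ of \eqref{eq:aniso}. Put
\[
 f=u^q,\qquad g=v^p,\qquad a=\frac1{q+1},\qquad b=\frac1{p+1},\qquad\gamma=n(a+b)-(n-2s)>0.
\]
We shall bound the finite quantity
\[
 E=\sup_{z\in\R^n}\int_{B_1(z)}\bigl(u^{q+1}+v^{p+1}\bigr)
\]
independently of the solution. In this section, constants depend only on $K,p,q$ and on any displayed subscripts.

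We begin with the mass estimates of \cite[Proposition~2.2]{MeiWei}. On a unit ball $B$ we have $u\ge c\int_Bg$ and $v\ge c\int_Bf$. Hence $\int_Bf\ge c(\int_Bf)^{pq}$, and similarly for $g$. This bounds $\int_B(f+g)$, and therefore also $\inf_Bu$ and $\inf_Bv$. Moreover, $K(x-y)\le C_rK(x'-y)$ when $|x-y|>r$ and $|x-x'|<1$. Thus
\begin{equation}\label{eq:mass}
 \int_B(f+g)\le C,\qquad\int_{|x-y|>r}K(x-y)(f+g)(y)\dd y\le C_r\quad(x\in\R^n).
\end{equation}

\subsection{The field on the infinite tree}

Consider the infinite tree in which vertices of degree $q+1$ alternate with vertices of degree $p+1$. Let $d_i$ be the degree of the vertex $i$. Put $\phi_i=u$ at vertices of the first type and $\phi_i=v$ at those of the second. For a finite subtree $T$, in which $i$ has degree $d_i^T$, define
\[
 \dd\M_T=\prod_{ij\text{ edge of }T}\mathsf N_{S_{ij}}(x_i-x_j)\dd\lambda(S_{ij})\prod_{i\in T}\phi_i(x_i)^{d_i-d_i^T}\dd x_i.
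\]
Attaching a new edge $ij$ at $i\in T$ multiplies this measure by
\[
 \phi_i(x_i)^{-1}\,\mathsf N_{S_{ij}}(x_i-x_j)\,\phi_j(x_j)^{d_j-1}\dd\lambda(S_{ij})\dd x_j.
\]
By \eqref{eq:aniso}, this is a probability kernel. The Ionescu--Tulcea theorem therefore gives a unique $\sigma$-finite measure $\M$ on configurations of the whole tree with marginals $\M_T$. We write $\M[\,\cdot\,]$ for its integral.

The formula for $\M_T$ shows three things.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The measure $\M$ is invariant under automorphisms of the tree that preserve types.
\item The marginal of $x_i$ is $\phi_i^{d_i}\dd x$. The marginal of an edge is $f(x)g(y)\mathsf N_S(x-y)\dd\lambda(S)\dd x\dd y$.
\item Let $\Lambda$ be a finite set of vertices. Given all the matrices and all the positions outside $\Lambda$, the positions in $\Lambda$ are Gaussian. Their density is proportional to the product of $\mathsf N_{S_{ij}}(x_i-x_j)$ over the edges that meet $\Lambda$.
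\end{enumerate}

For adjacent vertices $i,j$ define matrices $R_{ij}^0=0$ and
\[
 R_{ij}^{k+1}=\Bigl(I+\sum_{l\sim i,\ l\ne j}(S_{il}+R_{li}^k)^{-1}\Bigr)^{-1}.
\]
These increase with $k$ and are bounded by $I$. Their limits $R_{ij}$ satisfy the same recursion. One may think of $R_{ij}$ as the effective resistance of the part of the tree on the side of $i$, with each vertex grounded through a unit resistor. Put
\[
 R_i=\Bigl(I+\sum_{l\sim i}(S_{il}+R_{li})^{-1}\Bigr)^{-1},\qquad
 \theta_{ij}=\tr\bigl[R_i(S_{ij}+R_{ji})^{-1}\bigr].
\]
Since $R_i^{-1}=R_{ij}^{-1}+(S_{ij}+R_{ji})^{-1}$, we have
\begin{equation}\label{eq:theta}
 \theta_{ij}=\tr\bigl[R_{ij}(R_{ij}+R_{ji}+S_{ij})^{-1}\bigr]\in[0,n],
 \qquad\sum_{j\sim i}\theta_{ij}=n-\tr R_i.
\end{equation}
The second identity distributes the $n$ degrees of freedom of a vertex among its edges, up to the loss $\tr R_i$. A similar count gives the expected degree in wired spanning forests \cite{BLPS}.

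\subsection{The localized equipartition inequality}

Fix $z\in\R^n$ and put $\eta(x)=e^{-|x-z|^2/2}$. Fix also an edge $ij$ with $i$ of the first type, and define
\begin{gather*}
 E_f=\M[\eta(x_i)]=\int\eta u^{q+1},\qquad E_g=\M[\eta(x_j)]=\int\eta v^{p+1},\\
 D=\M\bigl[|\eta(x_i)-\eta(x_j)|\bigr],\qquad
 Q=\M\bigl[\eta(x_i)\|R_i\|+\eta(x_j)\|R_j\|\bigr].
\end{gather*}
Here $\|\cdot\|$ is the operator norm.

\begin{lemma}\label{lem:equipartition}
One has $|E_f-E_g|\le D$ and $\gamma E_f\le2nD+nQ$.
\end{lemma}

\begin{proof}
The first inequality is immediate. By \eqref{eq:mixture}, $\int\mathsf N_{rS}(y)\dd\lambda(S)=r^{-s}K(y)$. For $y\ne0$ we may differentiate at $r=1$, because for $r$ near $1$ the derivative of the integrand is dominated by $C\mathsf N_{2S}(y)$. We obtain
\[
 \int\langle S^{-1}y,y\rangle\,\mathsf N_S(y)\dd\lambda(S)=(n-2s)K(y).
\]
Consequently,
\begin{equation}\label{eq:virial}
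 (n-2s)E_f=\M\bigl[\eta(x_i)\langle S_{ij}^{-1}(x_i-x_j),x_i-x_j\rangle\bigr].
\end{equation}

Let $\Lambda$ consist of the vertices at distance less than $k$ from $\{i,j\}$. Under the finite measure $\eta(x_i)\M$, condition on all the matrices and on the positions outside $\Lambda$. The positions in $\Lambda$ are still Gaussian. The factor $\eta(x_i)$ adds $I$ to the inverse covariance at the vertex $i$.

Adding $I$ at all the other vertices of $\Lambda$ as well can only decrease the covariance. For this modified Gaussian, integrate out the vertices successively, starting from those farthest from the edge. The inverse covariance of $(x_i,x_j)$ is then the quadratic form
\[
 \langle(R_{ij}^k)^{-1}x_i,x_i\rangle+\langle(R_{ji}^k)^{-1}x_j,x_j\rangle+\langle S_{ij}^{-1}(x_i-x_j),x_i-x_j\rangle.
\]
So $x_i-x_j$ has covariance $\bigl(S_{ij}^{-1}+(R_{ij}^k+R_{ji}^k)^{-1}\bigr)^{-1}$. A second moment is at least the covariance. Hence the conditional expectation of the quadratic term in \eqref{eq:virial} is at least
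\[
 \tr\bigl[(R_{ij}^k+R_{ji}^k)(R_{ij}^k+R_{ji}^k+S_{ij})^{-1}\bigr].
\]
As $k\to\infty$, this tends to $\theta_{ij}+\theta_{ji}$. Fatou's lemma and $0\le\theta_{ji}\le n$ give
\[
 (n-2s)E_f\ge\M[\eta(x_i)\theta_{ij}]+\M[\eta(x_j)\theta_{ji}]-nD.
\]

By invariance, $\M[\eta(x_i)\theta_{il}]$ takes the same value for all $q+1$ neighbors $l$ of $i$. By \eqref{eq:theta}, this value is $a\,\M[\eta(x_i)(n-\tr R_i)]$. The same argument applies at $j$, with $b$ in place of $a$. Thus
\[
 (n-2s)E_f\ge naE_f+nbE_g-nQ-nD.
\]
Finally, use $E_g\ge E_f-D$.
\end{proof}

\subsection{Long edges and the energy bound}

\begin{lemma}\label{lem:errors}
For every integer $L\ge2$, one has $D+Q\le CE/L+C_L$.
\end{lemma}

\begin{proof}
Put $\delta=L^{-2}$. Call an edge $ll'$ \emph{long} if $\|S_{ll'}\|>\delta$ or $|x_l-x_{l'}|>\delta$.

On the unit sphere, the lower semicontinuous functions $\int_{\|S\|\le A}\mathsf N_S\dd\lambda$ increase to the continuous function $K$ as $A\to\infty$. By Dini's theorem the convergence is uniform. By homogeneity, there is then $r\in(0,\delta)$ such that
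\[
 \int_{\|S\|>\delta}\mathsf N_S(y)\dd\lambda(S)\le\delta K(y)\qquad\text{for }0<|y|\le r.
\]
Use this bound when $|x_l-x_{l'}|\le r$, and \eqref{eq:mass} otherwise. For every unit ball $B$ we obtain
\[
 \M\{x_l\in B,\ ll'\text{ is long}\}\le\delta E+C_L.
\]
Let $\eta^*(x)=\sup_{B_1(x)}(\eta+|\nabla\eta|)$. Summing over a lattice of unit balls that covers $\R^n$ gives, for every edge $ll'$,
\begin{equation}\label{eq:long}
 \M[\eta^*(x_l)]\le CE,\qquad
 \M\bigl[\eta^*(x_l)\one_{\{ll'\text{ is long}\}}\bigr]\le C\delta E+C_L.
\end{equation}
If $ij$ is not long, then $|\eta(x_i)-\eta(x_j)|\le\delta\eta^*(x_i)$. If it is long, we bound this difference by $\eta(x_i)+\eta(x_j)$. Hence $D\le C\delta E+C_L$.

To estimate $Q$, fix a simple path $i=i_0,i_1,\dots,i_L$, and suppose first that none of its edges is long. Put $\varrho_0=\|R_i\|$ and $\varrho_h=\|R_{i_hi_{h-1}}\|$ for $1\le h\le L$. Keeping only the next edge of the path in the recursion gives
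\[
 \varrho_h\le\psi(\varrho_{h+1}+\delta)\quad(0\le h<L),\qquad\psi(y)=\frac y{1+y}.
\]
The function $\psi$ is increasing and $1$-Lipschitz on $[0,\infty)$, and $\varrho_L\le1$. Therefore
\[
 \|R_i\|\le\frac1{L+1}+L\delta\le\frac2L.
\]

Otherwise, let $i_hi_{h+1}$ be the first long edge of the path. Then $|x_i-x_{i_h}|\le L\delta<1$, so $\eta(x_i)\|R_i\|\le\eta^*(x_{i_h})$. Summing \eqref{eq:long} over the $L$ possible values of $h$, we obtain
\[
 \M[\eta(x_i)\|R_i\|]\le CE/L+L(C\delta E+C_L).
\]
The same estimate holds at $j$. Since $L\delta=1/L$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aniso}]
Since $\gamma>0$, Lemmas~\ref{lem:equipartition} and~\ref{lem:errors} give $E_f+E_g\le CE/L+C_L$. Take the supremum over $z$, and then choose $L$ large. As $E$ is finite, we get $E\le C$ for every bounded positive solution.

Apply this bound to $(R^\alpha u(R\,\cdot),R^\beta v(R\,\cdot))$, where $\alpha+2s=p\beta$ and $\beta+2s=q\alpha$. It gives
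\[
 R^{\alpha+\beta+2s-n}\int_{B_R}\bigl(u^{q+1}+v^{p+1}\bigr)\le C\qquad\text{for all }R>0.
\]
But $\alpha+\beta+2s-n=\gamma/(1-a-b)$, which is positive because $pq>1$. Letting $R\to\infty$ gives a contradiction.
\end{proof}

\section{Further remarks}

\begin{remark}[Differential systems]\label{rem:pde}
Let $n\ge2$ and $0<s,t<1$. Suppose that $u,v>0$ are locally $C^{1,1}$, are integrable against $(1+|x|)^{-n-2s}$ and $(1+|x|)^{-n-2t}$ respectively, and solve $(-\Delta)^su=v^p$, $(-\Delta)^tv=u^q$. The proof of \cite[Proposition~1.1]{MeiWei} treats one equation at a time. It gives \eqref{eq:constants}, and hence \eqref{eq:two}. Conversely, the radial solutions of Theorem~\ref{thm:main} are bounded and smooth. So Corollary~\ref{cor:curve} holds for the differential system.

For $n\ge3$ and $-\Delta u_i=u_{i+1}^{p_i}$, the Riesz decomposition of positive superharmonic functions plays the same role. In that case Theorem~\ref{thm:main} reduces the Liouville problem to a system of ordinary differential equations.
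\end{remark}

\begin{remark}[Stable operators]\label{rem:stable}
Let $n\ge2$ and $0<s<1$. Consider the operator with symbol
\[
 A(\xi)=\int_{\Sph^{n-1}}|\xi\cdot\theta|^{2s}\omega(\theta)\dd\theta,
\]
where $\omega\ge0$ is bounded, even and not almost everywhere zero. Let $(r_j,\theta_j)$ be a Poisson process with intensity $\frac{s}{\Gamma(1-s)}r^{-1-s}\dd r\,\omega(\theta)\dd\theta$, and put $S=2\sum_jr_j\theta_j\theta_j^{\mathsf T}$. Almost surely $S$ is finite and positive definite, and $\E e^{-\langle S\xi,\xi\rangle/2}=e^{-A(\xi)}$. This is the conditionally Gaussian representation of symmetric stable laws \cite{ST}. The Green kernel is therefore $\int_0^\infty\E\,\mathsf N_{\tau^{1/s}S}\dd\tau$, which has the form \eqref{eq:mixture}. It is finite and continuous away from the origin because $\omega$ is bounded \cite{BogdanSztonyk}. Hence Theorem~\ref{thm:aniso} applies.
\end{remark}

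\begin{remark}[The curve is not given by the mean order]
One might guess that the critical curve is \eqref{eq:sub} with equality and with $2s$ replaced by $s+t$. For $(p,q)=(2,3)$ this is the line $s+t=5n/12$. At $(s,t)=(3n/10,n/10)$, however, both conditions in \eqref{eq:rectangle} are equalities, and multiples of $(1+|x|^2)^{s-n/2}$ and $(1+|x|^2)^{t-n/2}$ solve the system. For larger $t$ there is no solution by \cite{Le2021}. This point therefore lies on the critical curve, although $s+t=2n/5$ there.
\end{remark}

\begin{remark}[Real exponents]\label{rem:real}
By Lemma~\ref{lem:bounded}, each nonexistence statement in Theorem~\ref{thm:main} and Corollary~\ref{cor:curve} persists for all real exponents and orders in a neighborhood. On the radial side of our comparison, a fractional power is a radially decreasing weight and does no harm. On the side of a general solution, it is a weight that lacks the convexity required in Lemma~\ref{lem:reference}(b). Whether (i) implies (ii) for all real exponents remains open.
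\end{remark}

\section*{Acknowledgments}
The problem of unequal orders is taken from Mei and Wei \cite{MeiWei}. The mass estimates and the final scaling step in Section~\ref{sec:aniso} follow their paper and \cite{OpenAI}.

\end{document}
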